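\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\tX}{\tilde X}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Instantons and $\rho$-invariants]
{$SU(3)$ instantons and $\rho$-invariants of smooth 4-manifolds
with the homotopy type of $S^1\times L(n,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

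\maketitle

\section{Introduction}

Let $C$ be a cyclic group of order $n\geq 2$. Let $X$ be a closed oriented
$4$-manifold with $\pi_1(X)=\Z\times C$ whose universal cover $\tX$ is
homotopy equivalent to $S^3$. The $\rho$-invariant of $X$ is defined as
follows. Take a hypersurface $Y$ dual to a generator of $H^1(X;\Z)$, and let
$\tilde Y\subset\tX$ be its $C$-cover. Some multiple $m\tilde Y$ bounds a
compact oriented free $C$-manifold $\tilde V$, and as in \cite{AS} we put
\[
\rho_X(g)=\frac1m\Sign(g,\tilde V),\qquad g\in C-\{1\}.
\]
This does not depend on $Y$, since every compact piece of $\tX$ has zero
intersection form. If $X=S^1\times L$, where $L$ is the lens space with
rotation numbers $a,b$ for a generator $g$, then
\begin{equation}\label{lens}
\rho_X(g^j)=\cot\frac{\pi aj}{n}\,\cot\frac{\pi bj}{n},\qquad 0<j<n.
\end{equation}

In the topological category $\rho$ is very flexible. Surgery works for
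$\Z\times C$ by \cite{FQ}, and the action of the Wall group $L_5$ produces
infinitely many manifolds homotopy equivalent to $S^1\times L$. These are the
examples of Kwasik and Schultz \cite{KS}; see also \cite{KPR}. Their
$\rho$-invariants fill a coset of a lattice of rank $[n/2]$. They have zero
Kirby--Siebenmann invariant, and all their finite covers have $b_2=0$, so the
usual obstructions to smoothing are absent. To our knowledge it has remained
open whether they are smoothable. This is a case of the question, discussed in
\cite{RS}, of whether $L_5$ acts on smooth $4$-manifolds. We show that the
smooth category is rigid when $n$ is a prime power.

\begin{theorem}\label{main}
Suppose that $X$ is smooth and that $n$ is a power of a prime $p$. Then
$\rho_X$ is the $\rho$-invariant of a lens space, that is, \eqref{lens} holds
for some integers $a,b$ prime to $n$.
\end{theorem}

The proof uses instantons of charge one on $\tX$, which has two periodic ends
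in the sense of Taubes \cite{T}. A slice of the $SU(2)$ moduli space bounds
$\tilde Y$, so $C$ must fix some instantons. Fixed points in moduli spaces have
been used to study group actions in \cite{F}, \cite{HL}, \cite{KL} and
\cite{AH}, and the invariant instantons of linear actions are described in
\cite{Au}. The existence of a fixed instanton gives only a congruence for
$\rho_X$. The new step is a vanishing theorem. An invariant instanton on a
bundle $E$ has an equivariant index $I(E)$ of rank zero. If $I(E)\neq0$, then
$E$ plus a suitable flat line bundle is a reducible point of a compact $SU(3)$
moduli space, and its link shows that such instantons cancel. The equation
$I(E)=0$ turns out to be exactly \eqref{lens}. Arguments with links of
reducibles go back to \cite{D1} and \cite{FS}, and the link of a whole
instanton moduli space appears in the theory of $PU(2)$ monopoles \cite{FL}.

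\begin{corollary}\label{nonsmooth}
For every lens space $L$ with $n=|\pi_1(L)|\geq2$, infinitely many pairwise
non-homeomorphic manifolds homotopy equivalent to $S^1\times L$ have zero
Kirby--Siebenmann invariant and no smooth structure.
\end{corollary}

For odd prime powers we obtain a classification.

\begin{corollary}\label{classify}
If $n$ is an odd prime power, then every closed smooth $4$-manifold homotopy
equivalent to $S^1\times L$ is topologically $h$-cobordant to $S^1\times L'$
for some lens space $L'$.
\end{corollary}

For general $n$ we do not determine $\rho_X(g)$ when the order of $g$ has two
distinct prime factors; see Remark \ref{composite}.

\section{Instantons on the universal cover}\label{analysis}

From now on $X$ is smooth, with a fixed metric. Let $T$ generate the factor
$\Z$ of the deck group. Choose a smooth $C$-invariant function
$\tau:\tX\to\R$ with $\tau\circ T=\tau+1$ and with regular level set
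$\tau^{-1}(0)=\tilde Y$. We write $L^2_{k,\delta}$ for the Sobolev space with
weight $e^{\delta|\tau|}$, smoothed near $\tau=0$.

\subsection{The linear theory}

\begin{lemma}\label{gap}
The Laplacian on the $2$-forms of $\tX$ is invertible on $L^2$, and on the
weighted spaces with $|\delta|$ small. For small $\delta>0$ the operator
$d^+:L^2_{3,\delta}\to L^2_{2,\delta}$ has a bounded right inverse, and its
kernel consists of forms $df$ with $f$ tending to a constant at each end.
\end{lemma}

\begin{proof}
Since $H^1(\tX)=H^2(\tX)=0$, the closed manifold $\tX/T$ has no second
cohomology with coefficients in any flat unitary line bundle. These bundles
form a circle, so the twisted Laplacians on $2$-forms have a common positive
lower bound. The Fourier transform over $\langle T\rangle$ gives invertibility
on $L^2$, and a small weight is a small perturbation. A multiple of
$d^*\Delta^{-1}$ is then a right inverse of $d^+$. If $d^+a=0$, integration by
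parts gives $da=0$, so $a=df$. The decay of $a$ gives the limits of $f$.
\end{proof}

We fix a small $\delta>0$. Let $E$ be a Hermitian bundle on $\tX$ which is
trivialized over the two ends, with fibers $E_+$ and $E_-$. We only consider
connections $A$ whose connection forms on the ends lie in $L^2_{3,\delta}$.
On $E$-valued $1$-forms we have
\[
D_A=d_A^{*,\delta}\oplus d_A^+:L^2_{3,\delta}\longrightarrow L^2_{2,\delta},
\]
where the adjoint is taken with the weight. By the weighted Poincar\'e
inequality, $d_A$ is injective with closed range on $L^2_{4,\delta}$, so
$d_A^{*,\delta}$ is onto. For the trivial line bundle, Lemma \ref{gap} shows
that $D$ is onto and has a one-dimensional kernel. Patching parametrices,
$D_A$ is always Fredholm. The same holds on any manifold whose ends are copies
of those of $\tX$.

\begin{definition}
The reduced index of $(E,A)$ is $I(E)=\Ind D_A-E_+-E_-$.
\end{definition}

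In a family this is a virtual bundle, and symmetries of $A$ act on it. For a
trivial line bundle $\ell$ we have $I(\ell)=-\ell$. For an $SU(r)$ bundle,
excision and the index theorem give
\begin{equation}\label{rank}
\rank_{\mathbb C}I(E)=2c_2(E)-r,
\end{equation}
where $c_2$ is taken relative to the ends.

\begin{proposition}\label{index}
Let $g\in C$ have order $d>1$, and let $\tilde g$ be a unitary lift to $E$
which preserves $A$, with $\tilde g^d$ a scalar. Let $t_\pm$ be the traces of
its limits on $E_\pm$. Then
\[
\tr(\tilde g\,|\,I(E))=-\frac{t_++t_-}{2}-\rho_X(g)\,\frac{t_+-t_-}{2}.
\]
\end{proposition}

\begin{proof}
Consider first the trivial real line bundle on
$N=\tilde V\cup m\{\tau\geq0\}$, where $\tilde V/C$ is chosen connected. The
cohomology at infinity of $\tX$ vanishes in degrees $1$ and $2$, because
$H^1,H^2,H^2_c$ and $H^3_c$ of $\tX$ vanish. Hence $H^2_c(N)\cong H^2(N)$, and
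\begin{equation}\label{seq}
0\to H^0(N)\to\R^m\to H^1_c(N)\to H^1(N)\to0
\end{equation}
is exact.

The kernel of $D$ is the space of closed decaying $1$-forms modulo
differentials of decaying functions. Such a form is exact near infinity, so
$\ker D=H^1_c(N)$. The cokernel consists of the self-dual harmonic forms in
$L^2_{0,-\delta}$, and these lie in $L^2$ by Lemma \ref{gap}.

We claim that the $L^2$ harmonic $2$-forms map isomorphically to $H^2(N)$.
Projecting compactly supported closed forms gives surjectivity. Suppose
$\eta=d\beta$ is harmonic and in $L^2$. Let $\psi$ be a cutoff function for one
end, and regard $\psi\beta$ as a form on $\tX$. By Lemma \ref{gap},
$d(\psi\beta)$ has an $L^2$ primitive, which differs from $\psi\beta$ by some
$df$. Subtracting $d(\psi f)$ from $\beta$ for each end, we get an $L^2$
primitive of $\eta$. So $\eta=0$, proving the claim. Thus
$\Ind D=H^1_c(N)-H^+(N)$.

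By Mayer--Vietoris $H_*(N;\Z)$ is finitely generated. The chain complex of the
free $C$-manifold $N$ is therefore equivalent to a finite complex of finitely
generated projective $\Z C$-modules. These are rationally free \cite{Sw}, so
the Lefschetz number of $g$ is zero. With \eqref{seq} and
$H^3(N)\cong H^1_c(N)^*$, this says
\[
2\tr(g|H^1_c(N))=m+\tr(g|H^2(N)).
\]
By Novikov additivity $\Sign(g,N)=\Sign(g,\tilde V)$. Hence
$\tr(g|\Ind D)=m(1-\rho_X(g))/2$. For the negative end the same computation
gives $m(1+\rho_X(g))/2$.

In the general case, multiply $\tilde g$ by a scalar so that $\tilde g^d=1$.
By averaging we may take $\tilde g$ constant in the trivializations of the
ends. Cutting off $A$ far out does not change the equivariant index. Now $m$
copies of $(\tX,E)$ agree, outside a compact set, with the two manifolds just
considered, carrying the product bundles $E_+$ and $E_-$. By excision the
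indices differ by an index on a closed manifold with a free action, and this
has trace zero at $g$. Subtracting $t_++t_-$ gives the formula.
\end{proof}

\subsection{Moduli spaces}

Let $G=SU(r)$ with $r=2$ or $3$, and let $c_2(E)=1$. Let $\tilde\B_r$ be the
space of $G$-connections as above, modulo gauge transformations $u$ with
$u-1\in L^2_{4,\delta}$. It is a Hilbert manifold, with slices
$\ker d_A^{*,\delta}$ (see \cite{T}, \cite{D2}). The group $G\times G$ acts on
it by changing the two trivializations, and $C$ acts by pullback. Put
$\B_r=\tilde\B_r/(G\times G)$, and let $M_r\subset\B_r$ be the set of
anti-self-dual connections. These have energy $8\pi^2$. To remove the
translations we use the smooth invariant function
\[
c(A)=\frac1{8\pi^2}\int_{\tX}\tau\,|F_A|^2 .
\]

By Lemma \ref{gap}, closed $L^2$ $2$-forms have $L^2$ primitives, so a sum of
line bundles has $c_2=0$. Hence every point of $\B_2$ is irreducible, and
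$\B_2$ is a Hilbert manifold. The section
\[
s(A)=(F_A^+,c(A))
\]
is Fredholm, with index bundle $I(\ad E)-\R$ of rank $4$. A reducible point of
$M_3$ splits uniquely as $E\oplus\ell$ with $E$ irreducible of rank two. The
curvature of $\ell$ is harmonic, so $\ell$ is trivial and $E\in M_2$.

\begin{lemma}\label{orient}
The determinant line of $I(\ad E)$ has a $G\times G$-invariant orientation
over $\tilde\B_r$. The orientation for $r=3$ induces one for $r=2$. If $n$ is
odd, they are $C$-invariant.
\end{lemma}

\begin{proof}
Since $H^3_c(\tX;\Z)=0$ and $\pi_4(SU(3))=0$, the gauge group for $r=3$ is
connected. So $\tilde\B_3$ is connected and simply connected, and has two
orientations. A connected group, or a group of odd order, preserves them. For
$r=2$ use $\ad(E\oplus\mathbb C)=\ad E\oplus E\oplus\R$.
\end{proof}

\begin{proposition}\label{compact}
Let $A_i\in M_r$ with $c(A_i)$ bounded. After passing to a subsequence, either
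$A_i$ converges in $\B_r$, or all its energy concentrates at a single point of
$\tX$. In the second case $A_i$ converges away from that point, in the
weighted norm, to the trivial connection.
\end{proposition}

\begin{proof}
Every compact $Q\subset\tX$ lies in a compact $Q'$ with the following
property. An anti-self-dual connection with small energy on $Q'$ can be written
over $Q$ as $d+a$, with
\begin{equation}\label{gauge}
\|a\|_{C^4(Q)}\leq \mathrm{const}\,\|F\|_{L^2(Q')}.
\end{equation}
Indeed, choose $Q'$ so that the loops of a neighborhood of $Q$ contract in its
interior, and take Uhlenbeck gauges on small balls. The transition functions
are within $O(\|F\|)$ of constants. These constants satisfy the cocycle
condition up to the same error, so over $Q$ they are within that error of a
coboundary. Patching gives \eqref{gauge}.

Consider a region where the energy of each block $\{j\leq\tau\leq j+1\}$ is
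below a small constant $\epsilon$. Apply \eqref{gauge} on long stretches and
use a slowly varying partition of unity. Lemma \ref{gap} then gives
\[
\|\phi\|^2\leq\mathrm{const}\,(\|d_A\phi\|^2+\|d_A^*\phi\|^2)
\]
for $2$-forms $\phi$ supported well inside the region. Since
$d_AF_A=d_A^*F_A=0$, a non-flat instanton of finite energy has a block of
energy at least $\epsilon$.

Next take $\phi$ to be $F_A$ times a cutoff and a truncation of
$e^{2\delta|\tau|}$. For small $\delta$ this bounds $e^{2\delta|\tau|}F_A$ in
$L^2$ on an end where all blocks have energy below $\epsilon$. We patch the
gauges \eqref{gauge} on successive translates of $Q$, rotating each by a
constant. The result is a gauge on the end in which $a$ is bounded in
$L^2_{4,2\delta}$. In particular, the energy of a finite energy instanton is a
multiple of $8\pi^2$.

Now translate each $A_i$ so that a fixed block has energy at least $\epsilon$,
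and take an Uhlenbeck limit. Either there is a bubble or the limit is not flat.
In both cases the full energy $8\pi^2$ is accounted for. So the blocks outside
a fixed compact set have energy below $\epsilon$ for large $i$, and the bounds
on the ends are uniform. They give convergence with weight $\delta$. They also
bound $c$ on the translates, so the translations were bounded.
\end{proof}

The second alternative is described by the collar theorem.

\begin{theorem}[Donaldson \cite{D1}, Taubes \cite{T}]\label{collar}
The center and scale identify an open set of regular points of $M_2$ with
$\tX\times(0,\lambda_0)$, by a diffeomorphism which commutes with the deck
group. A sequence whose energy concentrates at a point eventually lies in this
set, with scale tending to zero.
\end{theorem}

Taubes writes this for a manifold with one periodic end, but the number of ends
plays no role. The gluing proof (see \cite[\S\S7.2, 7.3, 8.2]{DK}) takes place
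near the bubble, and needs two facts about the rest of the manifold. The first
is that the deformation complex of the trivial connection has $H^1=H^2=0$,
which is Lemma \ref{gap}. The second is the convergence to the trivial
connection in Proposition \ref{compact}. The constants are uniform because $X$
is compact, and equivariance holds because the center and scale are defined by
the energy density.

\section{Invariant instantons}\label{invariant}

In this section and the next, $n$ is a power of $p$, and homology has
coefficients in $\mathbb F_p$.

\subsection{Localization}

Let $s$ be a Fredholm section over a Hilbert manifold $B$, with compact zero
set. If $p$ is odd we assume that its determinant line is oriented. The zero
set of a small generic perturbation is a closed manifold, and defines a class
$[s]\in H_*(B)$. If $B$ has a boundary, then $[s|_{\partial B}]$ maps to zero in
$H_*(B)$.

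Suppose that $P=\Z/p$ acts, preserving $s$ and the orientation. Over $B^P$ the
index bundle is the sum of an invariant part and a moving part $\nu$. The
invariant part is the index of the restricted section $s^P$. For odd $p$, the
eigenspaces of a generator make $\nu$ complex, and this orients $s^P$. Let $u$
be the polynomial generator of $H^*(BP)$. The equivariant Euler class $e(\nu)$
and its inverse are polynomials in $u^{\pm1}$ and in the characteristic classes
of the isotypic parts of $\nu$. Here and below, these are Chern classes for odd
$p$ and Stiefel--Whitney classes for $p=2$. Put
\[
\Phi(s)=\langle e(\nu)^{-1},[s^P]\rangle\in\mathbb F_p[u^{\pm1}].
\]

\begin{lemma}\label{local}
\begin{enumerate}
\item If $s$ has index zero, then $\Phi(s)$ is the number of zeros of $s$
modulo $p$.
\item Suppose instead that $s$ has index $4$, and that its zero set is the
union of a compact set and a transversely cut end $\Sigma\times(0,1]$. Suppose
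$P$ acts freely on the closed oriented $3$-manifold $\Sigma$, and
$[\Sigma/P]\neq0$ in $H_3(BP;\Z)$. Then $\Phi(s)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a representation $W$ and an equivariant bundle map $\phi$ from
$B\times W$ to the target of $s$ which covers the cokernels along the zero set.
Near $s^{-1}(0)\times0$, the set $\mathcal Y=\{(b,w):s(b)=\phi_b(w)\}$ is a
finite dimensional $P$-manifold. The Thom class of $W$ pulls back to a
compactly supported equivariant class $\theta$ on $\mathcal Y$. The
localization theorem (see \cite{tD}) gives $\int_{\mathcal Y}\theta=\Phi(s)$.
In case (1) the integral lies in $H^0(BP)$ and counts the zeros.

In case (2), $\Sigma/P$ is bordant over $BP$ to a lens space, because
$\Omega_3(BP)=H_3(BP;\Z)$. So $\Sigma$ bounds an oriented $P$-manifold $Q$ with
exactly one fixed point. Along the end, $\mathcal Y$ is the product of the zero
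set with a ball in $W$. Cut off the end and attach the product of $Q$ with this
ball. The integral of $\theta$ now lies in $H^{-4}(BP)=0$. It is the sum of
$\Phi(s)$ and the nonzero contribution of the new fixed point.
\end{proof}

\subsection{Types}

Let $H\subset C$ be a nontrivial subgroup with generator $h$. If $[A]\in\B_2$
is fixed by $H$, then every $g\in H$ has a lift $\tilde g$ to the $SU(2)$
bundle $E$ which preserves $A$. It is unique up to sign. The lifts form an
abelian group $\tilde H$, which acts on $E_+$, $E_-$ and $I(E)$.

\begin{lemma}\label{distinct}
If $g\neq1$, then the traces of $\tilde g$ on $E_+$ and $E_-$ are different.
\end{lemma}

\begin{proof}
As in the proof of Proposition \ref{index}, rescale $\tilde g$ to have the same
order as $g$, and make it constant and $A$ trivial on the ends. If the traces
were equal, the two representations would be isomorphic. We could then identify
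the two boundaries of $\{|\tau|\leq j\}$, for large $j$, and obtain an
equivariant bundle with $c_2=1$ on the closed manifold $\tX/T^{2j}$. But $g$
acts freely there, so its order divides $c_2$.
\end{proof}

We fix the sign of $\tilde h$ by requiring $t_+>t_-$. The \emph{type} of $[A]$
is the pair $\alpha=(\alpha_+,\alpha_-)$ of conjugacy classes in $SU(2)$ of the
limits of $\tilde h$. There are finitely many types. The points of type
$\alpha$ form an open and closed subset $\B(\alpha)$ of $\B_2^H$, preserved by
$C$. An invariant energy density cannot concentrate at a single point. So by
Proposition \ref{compact}, the restriction of $s$ to $\B(\alpha)$ has compact
zero set. For odd $p$ it is oriented by Lemma \ref{orient}, since the moving
part of the index is complex. We denote its class by
$[Z_\alpha]\in H_*(\B(\alpha))$.

By \eqref{rank} and Proposition \ref{index}, the virtual representation $I(E)$
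of $\tilde H$ has rank zero and depends only on $\alpha$.

\begin{definition}
The type $\alpha$ is \emph{linear} if $I(E)=0$ as a virtual representation.
\end{definition}

\begin{lemma}\label{linear}
If $H$ has a fixed point of linear type $\alpha$, then $\rho_X|_H$ is the
$\rho$-invariant of a lens space, and $[Z_\alpha]$ has dimension zero.
\end{lemma}

\begin{proof}
Write $E_\pm=e^{i\theta_\pm}\oplus e^{-i\theta_\pm}$ as sums of characters of
$\tilde H$. Then $\phi_1=\theta_++\theta_-$ and $\phi_2=\theta_+-\theta_-$
define characters of $H$. They are faithful by Lemma \ref{distinct}. For
$g\neq1$, Proposition \ref{index} gives
\[
\rho_X(g)=-\frac{t_++t_-}{t_+-t_-}
=-\frac{\cos\theta_++\cos\theta_-}{\cos\theta_+-\cos\theta_-}
=\cot\frac{\phi_1}2\cot\frac{\phi_2}2 .
\]
The traces on $\ad E_\pm$ are $t_\pm^2-1$. Applying the proposition again,
\[
\tr(g|I(\ad E))=1-\frac{t_+^2+t_-^2}{2}+\frac{(t_++t_-)^2}{2}
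=1+2\cos\phi_1+2\cos\phi_2 .
\]
The last expression is also correct for $g=1$. Thus $I(\ad E)-\R$ is the sum of
the two rotation representations $\phi_1,\phi_2$, and has no invariant part.
\end{proof}

\section{Vanishing for the nonlinear types}

\begin{theorem}\label{vanishing}
Suppose the type $\alpha$ is not linear. Then
$\langle\gamma,[Z_\alpha]\rangle=0$ for every polynomial $\gamma$ in the
characteristic classes of the $H$-isotypic parts of $I(\ad E)$.
\end{theorem}

\begin{proof}
Since $I(E)$ is nonzero and has rank zero, some eigenvalue $\chi$ of $\tilde h$
occurs in it with multiplicity $k>0$.

{\bf Step 1: the $SU(3)$ problem.}
Write $\E$ for the $SU(3)$ bundle, and choose matrices representing
$\alpha_\pm$. Let $\mathcal X\subset\tilde\B_3$ consist of the connections
preserved by a unitary lift of $h$ with limits $\alpha_\pm\oplus\chi$. After
dividing these limits by a cube root of $\chi$, we see that $\mathcal X$ is the
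fixed set of an element of $G\times G\times C$. So it is a Hilbert manifold.
Let $K$ be the product of the centralizers in $SU(3)$ of the two limits, modulo
the diagonal center $\Z/3$. Then $K$ acts on $\mathcal X$, freely on the
irreducible connections. The section $s=(F^+,c)$ restricts to $\mathcal X$, with
values in the invariant forms. Its zero set is compact by Proposition
\ref{compact}. For odd $p$ it is oriented by Lemma \ref{orient}.

Consider a reducible zero $E\oplus\ell$. The lift preserves the splitting.
Since $\ell$ is trivial, it acts on $\ell$ by a constant, which is an eigenvalue
of both $\alpha_+\oplus\chi$ and $\alpha_-\oplus\chi$. By Lemma \ref{distinct},
$\alpha_+$ and $\alpha_-$ have no common eigenvalue. So the constant is $\chi$,
and $E$ has type $\alpha$.

Let $\mathcal R$ be the reducible locus near these zeros. Then $\mathcal R/K$ is
an open subset of $\B(\alpha)\times\mathcal V$, where $\mathcal V$ is the space
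of decaying $H$-invariant imaginary $1$-forms modulo exact ones. On
$\mathcal V$ the equation is given by $d^+$, which is an isomorphism by Lemma
\ref{gap}. Thus the equations on $\mathcal R/K$ reduce to those on
$\B(\alpha)$. We perturb the latter, so that their zero set is a closed
manifold $Z\subset\B(\alpha)$ representing $[Z_\alpha]$.

{\bf Step 2: blowing up the reducibles.}
The stabilizer of a point of $\mathcal R$ is the circle of elements
$\mathrm{diag}(z,z,z^{-2})$, modulo $\Z/3$. We measure weights in the
coordinate $z^3$. The normal bundle $\mathcal N$ of $\mathcal R$ has weight one.
In a tubular neighborhood, the target of $s$ splits into parts
$\mathcal E_0\oplus\mathcal E_1$ of weights zero and one, and $s=(s_0,s_1)$ with
$s_1|_{\mathcal R}=0$. The normal derivative
\[
\sigma:\mathcal N\longrightarrow\mathcal E_1
\]
is complex linear and Fredholm. Its index is the invariant part of
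$I(E\otimes\ell^{-1})$. Here the terms $E_\pm$ in the definition of $I$ account
for the directions along the $K$-orbits. So $\sigma$ has complex index $k$.

As in \cite{KM}, pass to the real blow-up $\hat{\mathcal X}$ along
$\mathcal R$, and replace $s_1(y,v)$ by $s_1(y,v)/|v|$ for small normal vectors
$v$. The new section is smooth and Fredholm, and on the boundary it equals
$(s_0(y),\sigma_yv)$. Its zero set is compact. Indeed, $s_1(y,v)=\sigma_{y,v}v$
for a norm continuous family of operators with $\sigma_{y,0}=\sigma_y$. So for
zeros approaching $\mathcal R$, the Fredholm property makes $v/|v|$
subconverge.

The group $K$ acts freely on $\hat{\mathcal X}$ near the zero set. Hence the
perturbed boundary problem gives a closed manifold $\Lambda$, with a projection
$\pi:\Lambda\to Z$, which bounds a compact manifold in $\hat{\mathcal X}/K$.
For odd $p$ this is an oriented boundary.

{\bf Step 3: the hyperplane class extends.}
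The manifold $\tX/T$ is a spin homology $S^1\times S^3$. By \cite[\S2]{MRS},
after a generic perturbation by an imaginary $1$-form, its positive Dirac
operator is invertible when twisted by any flat unitary line bundle. The lifted
operator is therefore invertible on $L^2(\tX)$. Coupled to a connection in
$\tilde\B_3$ it is Fredholm, and has index $-1$ by excision. Let $\mathcal D$ be
its determinant line bundle.

The center $\Z/3$ acts trivially on $\mathcal D^3$, so we have a class
$t=-c_1(\mathcal D^3)$ on $\hat{\mathcal X}/K$. At $E\oplus\ell$ the Dirac
indices of $E$ and $\ell$ are $-1$ and $0$. Thus $\mathcal D^3$ has weight $-1$.
After tensoring with $\mathcal D^3$, the bundles $\mathcal N$ and
$\mathcal E_1$ descend to $Z$. The boundary over $Z$ is then the projective
bundle $\mathbb P(\mathcal N\otimes\mathcal D^3)$, and $t$ is its hyperplane
class.

Choose a finite rank subbundle $W\subset\mathcal E_1\otimes\mathcal D^3$ over
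$Z$ which covers the cokernels of $\sigma$, and put $U=\sigma^{-1}(W)$. Then
$\rank U=\rank W+k$. We may take $\Lambda$ to be the zero set of a generic
section of $W\otimes\mathcal O(1)$ over $\mathbb P(U)$. The class
$t^{k-1}e(W\otimes\mathcal O(1))$ is a monic polynomial in $t$ of degree
$\rank U-1$. Therefore
\begin{equation}\label{push}
\pi_*(t^{k-1}\cap[\Lambda])=\pm[Z].
\end{equation}
The sign is the same on all components, because both orientations come from
Lemma \ref{orient} and from complex structures on bundles of constant rank.

{\bf Step 4: the class $\gamma$ extends.}
Over compact subsets of $\mathcal X$, put $\mathcal L=(\det I(\E))^{-1}$ and
\[
J=I(\ad\E)-\bigl(I(\E)\otimes\mathcal L^{-1}\bigr)_\R-\R .
\]
By \eqref{rank}, $I(\E)$ has rank $-1$, so scalars act trivially on $J$. Hence
$J$ descends to a real virtual bundle on $\hat{\mathcal X}/K$, with an action of
$H$ on its fibers.

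Over $Z$ we have $I(\E)=I(E)-\ell$. The virtual bundle $I(E)$ is quaternionic
and has rank zero, so its determinant is equivariantly trivial. Thus
$\mathcal L\cong\ell$. We also have
\[
I(\ad\E)=I(\ad E)+I(E\otimes\ell^{-1})_\R-\R .
\]
It follows that $J|_\Lambda=\pi^*I(\ad E)$, as virtual $H$-bundles. So
$\pi^*\gamma$ extends over the null-bordism of $\Lambda$. By Step 3 so does $t$,
and \eqref{push} gives
\[
\pm\langle\gamma,[Z]\rangle=\langle t^{k-1}\pi^*\gamma,[\Lambda]\rangle=0 .
\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $H_j\subset C$ be the subgroup of order $p^j$. We prove by induction on
$j\geq1$ that $H_j$ has a linear type $\alpha$ for which the number of points of
$[Z_\alpha]$ is nonzero modulo $p$. For $H_j=C$, Lemma \ref{linear} then gives
the theorem.

\begin{proof}
{\bf The subgroup of order $p$.}
Fix $\lambda_1<\lambda_0/3$. On the collar of Theorem \ref{collar}, replace $c$
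by an invariant function which equals $\tau(x)$ at $(x,\lambda)$ for
$\lambda\leq\lambda_1$, equals $c$ for $\lambda\geq2\lambda_1$, and is a convex
combination of the two in between. The collar is a submanifold of $\B_2$, so
this change extends to a neighborhood. It does not affect the fixed instantons.
By periodicity $c-\tau$ is bounded for $\lambda_1\leq\lambda\leq2\lambda_1$. So
by Proposition \ref{compact}, the zero set of the modified section is the union
of a compact set and the transversely cut end $\tilde Y\times(0,\lambda_1]$.

The class of $\tilde Y/H_1$ generates
$H_3(\tX/H_1;\Z)\cong H^1_c(\tX/H_1;\Z)=\Z$. Since $\tX$ is $2$-connected, this
group maps onto $H_3(BH_1;\Z)=\Z/p$. Lemma \ref{local}(2) gives
\[
\sum_\alpha\langle e(\nu)^{-1},[Z_\alpha]\rangle\neq0,
\]
where the sum is over the types of $H_1$. By Theorem \ref{vanishing} only the
linear types contribute. For these $[Z_\alpha]$ has dimension zero, so one of
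them has a nonzero number of points modulo $p$.

{\bf The inductive step.}
Let $\alpha$ be such a type for $H_j\neq C$. The group $P=H_{j+1}/H_j$ acts on
$\B(\alpha)$ and preserves the restricted section, which has index zero. Its
fixed set is the union of the $\B(\beta)$, where $\beta$ runs over the types of
$H_{j+1}$ which restrict to $\alpha$. The bundle $\nu$ is a sum of
$H_{j+1}$-isotypic parts of $I(\ad E)$. Lemma \ref{local}(1) gives
\[
\sum_\beta\langle e(\nu)^{-1},[Z_\beta]\rangle\neq0 .
\]
Again only the linear types contribute, and one of them has a nonzero number of
points modulo $p$.
\end{proof}

We turn to Corollary \ref{nonsmooth}, and include a construction of the
topological examples.

\begin{proof}
Let $x\in L_4^h(\Z C)$. Attach $2$-handles to $L\times[0,1]$ along
null-homotopic circles so as to realize a form representing $x$. The new
boundary $Y$ maps to $L$ by a $\Z C$-homology equivalence. Its $\rho$-invariant
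is that of $L$ plus the multisignature of $x$. The multisignatures form a
subgroup of finite index in the real representation ring of $C$
\cite[\S13A]{W}.

The plus construction \cite[\S11.1]{FQ} gives a topological
$\Z[\Z\times C]$-homology cobordism $Q$ from $S^1\times Y$ to a manifold $X_x$
homotopy equivalent to $S^1\times L$. The Kirby--Siebenmann invariant of $X_x$
vanishes by cobordism invariance. Let $\tilde V$ be a cross-section of the
universal cover $\tilde Q$. Since $\tilde Q$ has the homology of $S^3$,
Mayer--Vietoris shows that $H_2(\tilde V)$ is the sum of the kernels of the maps
to the two halves of $\tilde Q$. Both kernels are invariant and isotropic. So
$\tilde V$ has zero equivariant signature, and $\rho_{X_x}$ is the
$\rho$-invariant of $Y$.

Let $P\subset C$ have prime order. The restrictions $\rho_{X_x}|_P$ take
infinitely many values. If $X_x$ is smoothable, then so is its cover with group
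$\Z\times P$, and Theorem \ref{main} allows only finitely many of these values.
Finally, $\rho$ is a homeomorphism invariant up to sign and automorphisms
of $C$.
\end{proof}

Next we prove Corollary \ref{classify}.

\begin{proof}
Let $X$ be the smooth manifold, and let $L'$ be the lens space given by Theorem
\ref{main}. The cross-section $Y$ and $L$ represent the same element of
$\Omega_3(BC)=\Z/n$. So $\rho_{L'}-\rho_L$ is the restriction of a virtual
character. Write $[L']-[L]$ as $k$ times the class of the lens space with
$a=b=1$. The latter has $\rho=-(1+\chi)^2/(1-\chi)^2$ for a faithful character
$\chi$. Hence there is a virtual character $\psi$ such that
$k(1+\chi)^2+(1-\chi)^2\psi$ vanishes away from the identity. It is then a
multiple of the regular character, so $n$ divides $4k$. Since $n$ is odd,
$[L']=[L]$. Thus $X$ is homotopy equivalent to $S^1\times L'$, compatibly with
$C$ and the orientations.

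We use the topological surgery sequence \cite[\S11.3]{FQ}, in its
$h$-cobordism form. As $H^2(X;\Z/2)=0$ and the signatures vanish, the normal
invariant is trivial. So $X$ arises from an element $x$ of
\[
L_5^h(\Z[\Z\times C])=L_5^h(\Z C)\oplus L_4^p(\Z C),
\]
where $L^p$ is the projective $L$-group \cite{R}. For odd $n$, the first summand
is zero and the multisignature is injective on the second \cite{B1},
\cite{B2}. The multisignature of $x$ is the equivariant signature of a
cross-section of the normal cobordism. Away from the identity it therefore
equals $\pm(\rho_X-\rho_{L'})=0$. So it is a multiple of the regular character,
and $x$ comes from $L_4(\Z)$. Such elements are the surgery obstructions of
normal invariants of $S^1\times L'\times[0,1]$ relative to the boundary, and
they act trivially.
\end{proof}

\begin{remark}\label{composite}
For any $n$, Theorem \ref{main} applied to finite covers shows that $\rho_X$
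has the form \eqref{lens} on every subgroup of prime power order. The induction
stops there, because it determines the number of invariant instantons only
modulo $p$. We do not know whether the theorem holds for all $n$.
\end{remark}

\begin{thebibliography}{KPR}

\bibitem[AH]{AH} N. Anvari and I. Hambleton, Cyclic group actions on
contractible 4-manifolds, Geom. Topol. 20 (2016).

\bibitem[AS]{AS} M. F. Atiyah and I. M. Singer, The index of elliptic operators
III, Ann. of Math. 87 (1968).

\bibitem[Au]{Au} D. M. Austin, $SO(3)$-instantons on $L(p,q)\times\R$,
J. Differential Geom. 32 (1990).

\bibitem[B1]{B1} A. Bak, Odd dimension surgery groups of odd torsion groups
vanish, Topology 14 (1975).

\bibitem[B2]{B2} A. Bak, The computation of even dimension surgery groups of
odd torsion groups, Comm. Algebra 6 (1978).

\bibitem[tD]{tD} T. tom Dieck, Transformation groups, de Gruyter, 1987.

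\bibitem[D1]{D1} S. K. Donaldson, An application of gauge theory to four
dimensional topology, J. Differential Geom. 18 (1983).

\bibitem[D2]{D2} S. K. Donaldson, Floer homology groups in Yang--Mills theory,
Cambridge University Press, 2002.

\bibitem[DK]{DK} S. K. Donaldson and P. B. Kronheimer, The geometry of
four-manifolds, Oxford University Press, 1990.

\bibitem[FL]{FL} P. Feehan and T. Leness, $PU(2)$ monopoles and links of
top-level Seiberg--Witten moduli spaces, J. Reine Angew. Math. 538 (2001).

\bibitem[FS]{FS} R. Fintushel and R. Stern, Pseudofree orbifolds, Ann. of Math.
122 (1985).

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, Topology of 4-manifolds, Princeton
University Press, 1990.

\bibitem[F]{F} M. Furuta, A remark on a fixed point of finite group action on
$S^4$, Topology 28 (1989).

\bibitem[HL]{HL} I. Hambleton and R. Lee, Perturbation of equivariant moduli
spaces, Math. Ann. 293 (1992).

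\bibitem[KPR]{KPR} D. Kasprowski, M. Powell and A. Ray, Counterexamples in
4-manifold topology, EMS Surv. Math. Sci. 9 (2022).

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, Monopoles and three-manifolds,
Cambridge University Press, 2007.

\bibitem[KL]{KL} S. Kwasik and T. Lawson, Nonsmoothable $\Z_p$ actions on
contractible 4-manifolds, J. Reine Angew. Math. 437 (1993).

\bibitem[KS]{KS} S. Kwasik and R. Schultz, Toral and exponential stabilization
for homotopy spherical spaceforms, Math. Proc. Cambridge Philos. Soc. 137
(2004).

\bibitem[MRS]{MRS} T. Mrowka, D. Ruberman and N. Saveliev, Seiberg--Witten
equations, end-periodic Dirac operators, and a lift of Rohlin's invariant,
J. Differential Geom. 88 (2011).

\bibitem[R]{R} A. Ranicki, Algebraic $L$-theory II: Laurent extensions, Proc.
London Math. Soc. 27 (1973).

\bibitem[RS]{RS} D. Ruberman and N. Saveliev, Casson-type invariants in
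dimension four, in Geometry and topology of manifolds, Fields Inst. Commun. 47,
2005.

\bibitem[Sw]{Sw} R. G. Swan, Induced representations and projective modules,
Ann. of Math. 71 (1960).

\bibitem[T]{T} C. H. Taubes, Gauge theory on asymptotically periodic
4-manifolds, J. Differential Geom. 25 (1987).

\bibitem[W]{W} C. T. C. Wall, Surgery on compact manifolds, 2nd ed., American
Mathematical Society, 1999.

\end{thebibliography}

\end{document}
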